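\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\hl}{\widehat{\ell}}

\title{An FPTAS for the Chow Parameters Problem and\\
the Approximability of the Inverse Semivalue Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a weighted voting game, a coalition wins when its total weight reaches a
threshold, and a power index measures how much each player affects the outcome.
The inverse problem asks for a game with prescribed indices. Solving it exactly
is intractable, so the main question is how well it can be approximated.
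We give a deterministic algorithm that, given the Chow parameters of any linear
threshold function on $n$ variables, reconstructs the function to error $\eps$
in time $\poly(n,1/\eps)$. This answers a question of De, Diakonikolas, Feldman,
and Servedio, whose algorithm is quasi-polynomial in $1/\eps$, and it gives a
fully polynomial approximation scheme (FPTAS) for the inverse Banzhaf problem
on realizable targets. For games with a prescribed quota, we obtain an FPTAS
for every semivalue whose defining measure has compact support in $(0,1)$, and
a polynomial time approximation scheme for every measure on $(0,1)$.
The Shapley value is harder: inverse polynomial accuracy is NP-hard to
achieve, even for targets that are exponentially close to realizable.
\end{abstract}

\section{Introduction}

\subsection{Background and Motivation}
Councils, shareholder meetings, and international bodies often decide by
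weighted voting. The weight of a voter can be a poor guide to her influence,
which is measured instead by a \emph{power index}. The two standard choices,
the Banzhaf index~\cite{Ban65} and the Shapley value~\cite{SS54}, belong to the
family of \emph{semivalues}~\cite{DNW81}. The designer of a voting rule faces
the \emph{inverse} problem: she knows how much power each voter should have,
and she needs weights that deliver it.

The same problem arises in threshold logic and learning theory.
Chow~\cite{Cho61} proved that a linear threshold function (LTF) is determined
by its $n+1$ Fourier coefficients of degree at most one. Recovering the
function from these numbers is the \emph{Chow parameters problem}. For a voting
game, the degree-one coefficients are the non-normalized Banzhaf indices.

Diakonikolas and Pavlou~\cite{DP19} showed that, for all regular semivalues,
the exact inverse problem lies outside the polynomial hierarchy unless the
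hierarchy collapses. The natural goal is therefore to reach error $\eps$ in
time $\poly(n,1/\eps)$. De, Diakonikolas, Feldman, and Servedio~\cite{DDFS14}
asked whether this is possible for the Chow parameters, and~\cite{DP19} asked
for approximation algorithms for general semivalues.

\subsection{Our Contributions}
\emph{We show that the Chow parameters problem and the inverse Banzhaf problem
have deterministic fully polynomial approximation schemes}
(Theorem~\ref{thm:main}). No assumption is made on the weights of the unknown
function. As in~\cite{DDFS14}, the target must be realizable up to a
quasi-polynomially small error.

We then turn to general semivalues, in the formulation of~\cite{DP19} where the
quota is part of the input (Theorem~\ref{thm:semi}). For realizable targets we
give an approximation scheme for every semivalue defined by a measure on
$(0,1)$. It is fully polynomial if the measure has compact support in $(0,1)$.
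For the Shapley value it is polynomial for each fixed error and quota, with
the error measured in the $\ell_1$ norm.

Finally, we prove that Theorem~\ref{thm:main} has no analogue for the Shapley
value unless $\mathrm{P}=\mathrm{NP}$ (Theorem~\ref{thm:hard}). Thus
approximation separates the two classical indices.

\subsection{Related work}
Heuristics and exponential time exact methods for the inverse problem appear
in, e.g.,~\cite{APL07,KKZ12,Kur12}. O'Donnell and Servedio~\cite{OS11} gave the
first approximation scheme for the Chow parameters problem, with running time
doubly exponential in $\poly(1/\eps)$. The algorithm of~\cite{DDFS14} runs in
time $\widetilde O(n^2)\cdot(1/\eps)^{O(\log^2(1/\eps))}$, and in fully
polynomial time if the unknown LTF has integer weights of size $\poly(n)$.
Its running time is at least polynomial in the magnitude of the weights it
outputs. No algorithm with this feature can be fully polynomial in general,
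because an $\eps$-approximator may need integer weights of size
$(1/\eps)^{\Omega(\log\log(1/\eps))}$; see~\cite{Has94,DDFS14}.

For the Shapley value, De, Diakonikolas, and Servedio~\cite{DDS17} achieve any
constant $\ell_2$ error in fixed polynomial time, provided the quota is not too
skewed. They do not need to know the quota. Our $\ell_1$ guarantee is stronger
when power is spread over many players, since all such power vectors are close
in $\ell_2$. Diakonikolas, Pavlou, Peebles, and Stewart~\cite{DPPS22} develop a
unified approximation method for semivalues and evaluate it experimentally.
Reconstruction from a subset of the indices is studied in~\cite{BDSV21}. To our
knowledge, no earlier algorithm solves the Chow parameters problem for
arbitrary LTFs in time $\poly(n,1/\eps)$.

The ellipsoid method was used in~\cite{GNR15,DP19} to prove hardness results
about polytopes of power indices. We use it as an algorithm. Our cutting planes
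come from the identity behind Chow's theorem and from its fixed-quota version
in~\cite{DP19}. Rounding followed by dynamic programming is a familiar tool in
approximate counting~\cite{Dye03}.

We also need to bound the number of subset sums of a vector in terms of its
concentration probability. This question was raised by Nederlof, Pawlewicz,
Swennenhuis, and Wegrzycki~\cite{NPSW21} and studied further by Jain, Sah, and
Sawhney~\cite{JSS21}, who conjectured a quadratic bound. The bounds in those
papers are too weak for us, so we include a full proof of a polynomial one
(Proposition~\ref{prop:sums}). It serves only as a tool, and we claim no
priority for it. The proof rests on inequalities of Ginibre~\cite{Gin70},
Regev and Stephens-Davidowitz~\cite{RS17}, and Price~\cite{Pri16}.

\section{Preliminaries}

\paragraph{Notation}
We identify $x\in\{0,1\}^n$ with a coalition of size $|x|$, and we put $r=n+1$.
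Let $\mu_p$ be the product distribution with $\mu_p(x_i=1)=p$. Unless marked
otherwise, $\E$ and $\Pr$ refer to $\mu_{1/2}$. A \emph{form} is a function
$\ell(x)=w\cdot x-t$ on $\{0,1\}^n$. We write $R(\ell)$ for its set of values
and $\rho_p(\ell)=\max_z\mu_p(\ell=z)$. All inputs are rational,
$0<\eps<1/2$, and running times omit a factor polynomial in the input length.

\begin{definition}[Linear Threshold Function]
The LTF of a form $\ell=w\cdot x-t$ is the function $f_\ell$ that equals $1$
where $\ell\ge0$ and $0$ elsewhere. It is a \emph{weighted voting game} if
$w\ge0$. The game has \emph{quota} $q$ if it has such a representation with
$\sum_iw_i=1$ and $t=q$.
\end{definition}

Put $y=y(x)=(1,2x_1-1,\dots,2x_n-1)$, with coordinates numbered from $0$.
The \emph{Chow parameters} of $f$ form the vector $\chi(f)=\E[(2f-1)y]$.

\paragraph{Semivalues}
We use the representation of Dubey, Neyman, and Weber~\cite{DNW81}, excluding
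atoms at $0$ and $1$.

\begin{definition}[Semivalues]
Let $\xi$ be a probability measure on $(0,1)$. The semivalue vector $\psi(h)$
of $h:\{0,1\}^n\to\mathbb{R}$ is given by
\[
\psi_i(h)=\int I^p_i(h)\,d\xi(p),\qquad
I^p_i(h)=\E_{\mu_p}\big[h(x^{i\to1})-h(x^{i\to0})\big]
=\frac{\E_{\mu_p}[h(x)(x_i-p)]}{p(1-p)}.
\]
\end{definition}

The point mass at $1/2$ gives the Banzhaf indices $\beta_i(f)=\chi_i(f)$, and
Lebesgue measure gives the Shapley values $\Sh_i(f)$. Both are unchanged if a
weighted voting game $f$ is replaced by its \emph{dual} $1-f(\mathbf 1-x)$,
which is again a weighted voting game. We regard $\xi$ as fixed, and we assume
that the numbers $\pi_s=\int p^s(1-p)^{n-1-s}d\xi$, $0\le s<n$, are rational
and computable in time $\poly(n)$.

\paragraph{Reformulation of Semivalues}
Set $\pi_{-1}=\pi_0$ and $\pi_n=\pi_{n-1}$. Much as in~\cite{DP19}, define the
measure $m(x)=\pi_{|x|-1}+\pi_{|x|}>0$, and let
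$\langle h,h'\rangle=\sum_xm(x)h(x)h'(x)$. Then
\begin{equation}\label{eq:reform}
\psi_i(h)=\sum_xh(x)\big(m(x)x_i-\pi_{|x|}\big).
\end{equation}
From the definition of $\pi_s$ and from $\sum_s\binom{n-1}{s}\pi_s=1$ we get
\begin{equation}\label{eq:mass}
m(x)\ge\int\mu_p(x)\,d\xi(p),\qquad \sum_xm(x)\le2r .
\end{equation}

\paragraph{Inverse Semivalue Problem}
The approximate version of the problem of~\cite{DP19} is the following.

\medskip
\noindent\fbox{\parbox{0.97\textwidth}{
\textbf{Name:} Approximate SV$_\xi$-Inverse Problem

\smallskip
\textbf{Input:} An error $\eps$, a quota $q\in(0,1)$, and the vector
$c=\psi(f)$ of an unknown weighted voting game $f$ with quota $q$.

\smallskip
\textbf{Question:} Find a weighted voting game $g$ with quota $q$ such that
$\|\psi(g)-c\|\le\eps$.}}
\medskip

We use two known results.

\begin{fact}[{\cite[Theorem 7]{DDFS14}}]\label{fact:chow}
There is an integer $B(\eps)=2^{O(\log^3(1/\eps))}$ with the following
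property. If $f$ is an LTF, $G:\{0,1\}^n\to[-1,1]$, and
$\|\E[Gy]-\chi(f)\|_2\le1/B(\eps)$, then $\E|2f-1-G|\le\eps$.
\end{fact}

\begin{fact}[{\cite[Theorems 3.2.1 and 6.4.1]{GLS88}}]\label{fact:ell}
Let $Q\subseteq\mathbb{R}^d$ be a closed convex set given by a separation
oracle.
\begin{enumerate}[(i)]
\item If $Q$ lies in the ball of radius $B$ about the origin, then in oracle
time $\poly(d,\log B,\log(1/v))$ one can find a point accepted by the oracle
or certify that $Q$ has volume at most $v$.
\item If $Q$ is a polyhedron defined by inequalities of bit length at most $b$,
then one can decide whether $Q$ is empty in oracle time $\poly(d,b)$.
\end{enumerate}
\end{fact}

\section{Main Result: Approximation Schemes for the Inverse Problem}

\subsection{Statement of Main Result and Proof Overview}

\begin{theorem}[Main Result]\label{thm:main}
There is a function $\kappa(\eps)=2^{-O(\log^3(1/\eps))}$ such that the
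following tasks can be solved in deterministic time $\poly(n,1/\eps)$.
\begin{enumerate}[(a)]
\item Given $c$ with $\|c-\chi(f)\|_2\le\kappa(\eps)$ for an unknown LTF $f$,
find an LTF $g$ with $\Pr[f\ne g]\le\eps$.
\item Given $c$ with $\|c-\beta(f)\|_2\le\kappa(\eps/n)$ for an unknown
weighted voting game $f$, find a weighted voting game $g$ with
$\|\beta(g)-\beta(f)\|_1\le\eps$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:semi}
The Approximate SV$_\xi$-Inverse Problem can be solved deterministically
\begin{enumerate}[(a)]
\item in the $\ell_1$ norm in time $\poly(n,1/\eps)$, if $\xi$ has compact
support in $(0,1)$;
\item in the $\ell_1$ norm in time $(n/\eps')^{O(1/\eps')}$, where
$\eps'=\eps q(1-q)$, for the Shapley value;
\item in the $\ell_2$ norm in time $\poly(n)$, for every $\xi$ and all fixed
$\eps$ and $q$.
\end{enumerate}
\end{theorem}

\paragraph{Proof Overview}
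We search for the weights with the ellipsoid method, whose cost depends on
their bit length and not on their magnitude. If a candidate form $\ell$ is
wrong, then the difference between the target and the indices of $f_\ell$ is a
cutting plane. These indices are \#P-hard to compute. Sampling is too
inaccurate, because LTFs at distance $\eps$ can have Chow parameters that are
super-polynomially close~\cite{DDFS14}.

We therefore cut with the \emph{exact} indices of a \emph{nearby} function.
We reveal the binary digits of the coefficients of $\ell$, most significant
first, for as long as the truncated form takes only polynomially many values.
Its indices can then be computed exactly, even if its weights are large.
If we have to stop before the last digit, the next truncation takes many
values. By Proposition~\ref{prop:sums}, none of these values is likely, so few
inputs lie near the threshold (Lemma~\ref{lem:round}). This is the situation
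in which the remaining digits do not matter: either the candidate is already
good, or the truncated form yields a valid cut
(Lemma~\ref{lem:convex} and Proposition~\ref{prop:quota}).

\subsection{Proof of Main Result}

\paragraph{Forms with Many Values}
We begin with the auxiliary bound.

\begin{prop}\label{prop:sums}
Every form $\ell$ with integer coefficients satisfies
$|R(\ell)|\le\rho_p(\ell)^{-50/(p(1-p))}$ for all $0<p<1$.
\end{prop}

\begin{proof}
We may take $\ell=w\cdot x$ with all $w_i\neq0$. Integrals over angles are
averages over $[0,2\pi]$. Call a finite sum
$V(\theta)=\sum_{a\in\mathbb{Z}}J_a(1-\cos a\theta)$ with all $J_a\ge0$ a
\emph{potential}, and define
\[
D(V)=-\ln\int e^{-V},\qquad
\E_V[h]=e^{D(V)}\int he^{-V},\qquad
K_V(s)=\E_V[\cos s\theta]\quad(s\in\mathbb{Z}).
\]
Expanding the exponential shows that $0\le K_V\le1$, and that $K_V>0$ on the
group generated by $\{a:J_a>0\}$. Fourier inversion at $\theta=0$ gives
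\begin{equation}\label{eq:sumK}
\sum_sK_V(s)=e^{D(V)}.
\end{equation}

\emph{Step 1: correlation inequalities.} We first recall the inequality
of~\cite{RS17,Pri16},
\begin{equation}\label{eq:rs}
K_V(s)^2K_V(s')^2\le K_V(s+s')K_V(s-s'),
\end{equation}
which can be proved by the change of variables of~\cite{Gin70}. We have
$V(\alpha+\alpha')+V(\alpha-\alpha')=2\sum_aJ_a(1-\cos a\alpha\cos a\alpha')$.
Hence there is a uniformly convergent expansion
$e^{-V(\alpha+\alpha')-V(\alpha-\alpha')}=\sum_jg_j(\alpha)g_j(\alpha')$
with real even functions $g_j$. The map
$(\alpha,\alpha')\mapsto(\alpha+\alpha',\alpha-\alpha')$ preserves the uniform
measure on the torus, so
\[
e^{-2D(V)}K_V(s)K_V(s')=\sum_j\widehat g_j(s+s')\,\widehat g_j(s-s').
\]
The case $s'=0$ reads $e^{-2D(V)}K_V(s)=\sum_j\widehat g_j(s)^2$, and
Cauchy--Schwarz gives~\eqref{eq:rs}.

By~\eqref{eq:rs} and the AM--GM inequality,
\[
\frac{\partial K_V(s)}{\partial J_a}
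=\frac{K_V(s+a)+K_V(s-a)}{2}-K_V(s)K_V(a)\ge0 .
\]
So for any potential $V'$, adding a potential to $V$ cannot increase
$\E_V[V']$. Since $D(V+V')-D(V)=\int_0^1\E_{V+\lambda V'}[V']\,d\lambda$, it
follows that $\lambda\mapsto D(\lambda V)$ is concave, that
$\E_V[V]\le D(V)$, and that any three potentials satisfy
\begin{equation}\label{eq:submod}
D(V+V''+V')-D(V+V'')\le D(V+V')-D(V).
\end{equation}

\emph{Step 2: choice of the potential.} Let
$U(\theta)=\sum_i(1-\cos w_i\theta)$ and $d(\lambda)=D(\lambda U)$. Since
$|1-p+pe^{\mathrm{i}\theta}|\le e^{-p(1-p)(1-\cos\theta)}$, Fourier inversion
gives $\rho_p(\ell)\le e^{-d(p(1-p))}$. By concavity,
\begin{equation}\label{eq:d1}
d(1)\le\frac{\ln(1/\rho_p(\ell))}{p(1-p)}.
\end{equation}
Put $\gamma=2/3$, $V_j(\theta)=\gamma^jU(2^j\theta)$, and
$V=\sum_{j=0}^{N-1}V_j$ for a large $N$. The quantity $D$ is monotone under
pointwise comparison and invariant under $\theta\mapsto2\theta$. Moreover
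$U(2\theta)\le4U(\theta)$ and $1+4\gamma\le\gamma^{-4}$. By~\eqref{eq:submod},
adding $V_j$ to $V_0+\dots+V_{j-1}$ therefore increases $D$ by at most
\[
D(V_{j-1}+V_j)-D(V_{j-1})\le d(\gamma^{j-5})-d(\gamma^{j-1}).
\]
These bounds telescope, and concavity gives
\begin{equation}\label{eq:DV}
D(V)\le\sum_{j=0}^4d(\gamma^{-j})\le14\,d(1).
\end{equation}

\emph{Step 3: $K_V$ is large on $R(\ell)$.} Let $K=K_V$ and $\varphi=-\ln K$.
The function $\varphi$ is finite and nonnegative on the group generated by the
$w_i$. For $s,a$ in this group, let $s_j=s+a-2^ja$. By~\eqref{eq:rs},
\[
\varphi(s+a)+\varphi(s_{j+1})\le2\varphi(s_j)+2\varphi(2^ja).
\]
Multiplying by $2^{-j-1}$ and summing over $0\le j<N$, we obtain
\begin{equation}\label{eq:lip}
(1-2^{-N})\,\varphi(s+a)\le\varphi(s)+\sum_{j<N}2^{-j}\varphi(2^ja).
\end{equation}
Deleting all terms of $V$ except $\gamma^j(1-\cos2^jw_i\theta)$ cannot increase
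$K$. Thus
\[
K(2^jw_i)\ge
\frac{\int\cos\theta\,\sinh(\gamma^j\cos\theta)}{\int\cosh(\gamma^j\cos\theta)}
\ge\frac{\gamma^j}{4}.
\]
We have $\varphi\le(1+\varphi)(1-K)$, and
$(3/4)^j(1+\ln(4\gamma^{-j}))\le2.4$ for all $j\ge0$. Hence
\[
\sum_{i}\sum_{j<N}2^{-j}\varphi(2^jw_i)
\le2.4\sum_i\sum_{j<N}\gamma^j\big(1-K(2^jw_i)\big)
=2.4\,\E_V[V]\le2.4\,D(V).
\]
Start from $\varphi(0)=0$ and apply~\eqref{eq:lip} once for each member of a
coalition $x$. For $N$ large enough, this gives
$\varphi(w\cdot x)\le(1-2^{-N})^{-n}\cdot2.4\,D(V)\le2.5\,D(V)$.
By~\eqref{eq:sumK}, $|R(\ell)|\le e^{3.5D(V)}$. The proposition follows
from~\eqref{eq:d1} and~\eqref{eq:DV}.
\end{proof}

\paragraph{Adaptive Rounding}
Both algorithms use the following subroutine.

\begin{lemma}\label{lem:round}
Given an integer form $\ell$, an integer $H\ge r$, $\delta\in(0,1)$, and
$\eta\in(0,1/2]$, one can compute in time $(H/\delta)^{O(1/\eta)}$ an integer
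$k\ge0$ and an integer form $\hl$ such that:
\begin{enumerate}[(i)]
\item $|\hl(x)-2^{-k}\ell(x)|\le r$ for all $x$, and $\hl=\ell$ if $k=0$;
\item if $k>0$, then $\mu_p(|\hl|\le H)\le\delta$ for all $p\in[\eta,1-\eta]$.
\end{enumerate}
In the same time one can list, for all $z\in R(\hl)$ and all $s,i$, the number
of $x$ with $\hl(x)=z$ and $|x|=s$, and the number of these with $x_i=1$.
\end{lemma}

\begin{proof}
Obtain $\ell_k$ by rounding the $r$ coefficients of $2^{-k}\ell$ toward zero.
Then $|\ell_k-2^{-k}\ell|\le r$ and $|\ell_{k-1}-2\ell_k|\le r$ everywhere. Let
$T=\lceil7H/\delta\rceil^{\lceil100/\eta\rceil}$. Start from the least $k$ with
$\ell_k=0$, and decrease $k$ as long as $k>0$ and $|R(\ell_{k-1})|\le T$.
Return the final $k$ and $\hl=\ell_k$.

To test whether a form has at most $T$ values, list the subset sums of its
first $j$ weights for $j=1,\dots,n$. These sets are nested, so we may stop as
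soon as one has more than $T$ elements. Since $|R(\hl)|\le T$, the usual dynamic
program over partial sums and coalition sizes computes the required counts in
time $\poly(n,T)$.

Suppose that the final $k$ is positive, so that $|R(\ell_{k-1})|>T$. For
$p\in[\eta,1-\eta]$ we have $p(1-p)\ge\eta/2$, and Proposition~\ref{prop:sums}
gives $\rho_p(\ell_{k-1})\le T^{-\eta/100}\le\delta/(7H)$. If
$|\ell_k(x)|\le H$, then $\ell_{k-1}(x)$ is one of the at most $7H$ integers
in $[-3H,3H]$. This proves (ii).
\end{proof}

\paragraph{Minimizing a Convex Surrogate}
For $c,u\in\mathbb{R}^{n+1}$, define
\[
\Phi_c(u)=\E\max\{|u\cdot y|,1\}-c\cdot u .
\]
For $G:\{0,1\}^n\to[-1,1]$, define the affine function
\[
\Phi^G_c(u)=(\E[Gy]-c)\cdot u+\E[1-|G|].
\]
Since $\max\{|z|,1\}=\max_{|a|\le1}(az+1-|a|)$, we have
$\Phi_c=\max_G\Phi_c^G$. The next lemma finds a point where $\Phi_c$ is small
without having to evaluate $\Phi_c$ at every query.

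\begin{lemma}\label{lem:convex}
Let $\mathcal K$ be $\mathbb{R}^{n+1}$ or its nonnegative orthant. There is a
deterministic algorithm that, given $c$, $\eps$, and $B\ge1$, runs in time
$\poly(n,1/\eps,\log B)$ and either fails or returns $u\in\mathcal K$ with
$\|u\|_2\le2B$ and $\Phi_c(u)\le4\eps$. It does not fail if some
$u^*\in\mathcal K$ has $\|u^*\|_2\le B$ and $\Phi_c(u^*)\le2\eps$.
\end{lemma}

\begin{proof}
Let $Q=\{u\in\mathcal K:\|u\|_2\le2B,\ \Phi_c(u)\le3\eps\}$. Since
$\E|u\cdot y|\le\|u\|_2$, the function $\Phi_c$ is $(1+\|c\|_1)$-Lipschitz in
$\ell_2$. So if $u^*$ exists, then $Q$ contains the cube $u^*+[0,s]^{r}$, where
$s=\eps/(r(1+\|c\|_1))$. By Fact~\ref{fact:ell}(i) with $v=s^r/2$, it suffices
to answer each query $u$ with either a valid output or a linear inequality
that holds on $Q$ and fails at $u$.

Such an inequality is immediate if $u\notin\mathcal K$ or $\|u\|_2>2B$.
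Otherwise, let $H=\lceil4r/\eps\rceil$, and round the coefficients of the form
$x\mapsto Hu\cdot y(x)$ to integers. Apply Lemma~\ref{lem:round} to the result,
with $\delta=\eps$ and $\eta=1/2$. For $u'=2^{-k}u$ we get
\[
|\hl(x)/H-u'\cdot y(x)|\le2r/H\le\eps/2\qquad\text{for all }x.
\]
Let $G$ be the sign of $\hl$ where $|\hl|>H$, and $0$ elsewhere. The counts in
Lemma~\ref{lem:round} give the coefficients of $\Phi_c^G$ exactly. Since
$\max\{|\hl/H|,1\}=G\hl/H+1-|G|$, we have
\[
\Phi_c(u')\le\Phi_c^G(u')+\eps .
\]
If $\Phi^G_c(u')\le3\eps$, then $u'$ is a valid output.

Suppose that $\Phi^G_c(u')>3\eps$. We claim that $\Phi_c^G(u)>3\eps$ too. This
is clear if $k=0$. If $k>0$, the constant term $\Pr[|\hl|\le H]$ of $\Phi_c^G$
is at most $\eps$. The linear part is then positive at $u'$, and hence larger
at $u=2^ku'$. So the inequality $\Phi_c^G\le3\eps$ fails at $u$. It holds on
$Q$ because $\Phi_c^G\le\Phi_c$.
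\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $F=2f-1$, $\chi=\chi(f)$, and $B=B(\eps)$. We have
$\Phi_\chi(u)=\E[\max\{|u\cdot y|,1\}-F\,(u\cdot y)]$. The integrand is
nonnegative, and it is at least $1$ where $F\,(u\cdot y)\le0$. So the LTF $g_u$
of the form $u\cdot y(x)$ satisfies
\begin{equation}\label{eq:cert}
\Pr[f\ne g_u]\le\Phi_\chi(u).
\end{equation}
The expression $\Phi_\chi^G(u)$ is affine in $u$ and concave in $G$. By the
minimax theorem,
\[
\min_{\|u\|_2\le B}\Phi_\chi(u)
=\max_G\Big(\E[1-|G|]-B\,\|\E[Gy]-\chi\|_2\Big).
\]
If the norm on the right exceeds $1/B$, the bracket is negative. Otherwise
Fact~\ref{fact:chow} gives $\E[1-|G|]\le\E|F-G|\le\eps$. Hence there is $u^*$
with $\|u^*\|_2\le B$ and $\Phi_\chi(u^*)\le\eps$.

(a) Suppose that $\|c-\chi\|_2\le\eps/(2B)$. Then $|\Phi_c-\Phi_\chi|\le\eps$
on the ball of radius $2B$. Lemma~\ref{lem:convex} returns $u$ with
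$\Phi_\chi(u)\le5\eps$, and $\Pr[f\ne g_u]\le5\eps$ by~\eqref{eq:cert}.
Now replace $\eps$ by $\eps/5$.

(b) Suppose that $\|c-\beta(f)\|_2\le\eps/(2B)$. Passing to the dual if
necessary, we may assume that $\chi_0\ge0$. Then all coordinates of $\chi$ are
nonnegative. The first term of $\Phi_\chi$ is invariant under sign changes of
the coordinates of $u$, so we may take $u^*\ge0$.

We do not know $\chi_0$. For a guess $z\in[0,1]$, run Lemma~\ref{lem:convex}
on the orthant with the vector $(z,c)$. On the orthant, $\Phi_{(z,c)}$ is
nonincreasing in $z$, so the run succeeds whenever $z\ge\chi_0$. Bisection from
$[0,1]$ therefore maintains an interval $[z^-,z^+]$ such that $z^-\le\chi_0$
and the run at $z^+$ succeeds. Stop when $z^+-z^-\le\eps/(2B)$, and let $u$ be
the output at $z^+$. Then
\[
\Phi_\chi(u)\le\Phi_{(z^+,c)}(u)+(z^+-\chi_0)u_0+\eps\le6\eps .
\]
The function $g_u$ is a weighted voting game, and
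$\|\beta(g_u)-\beta(f)\|_1\le2n\Pr[f\neq g_u]\le12n\eps$.
Now replace $\eps$ by $\eps/(12n)$.
\end{proof}

\paragraph{General Semivalues with a Prescribed Quota}
A semivalue need not determine the Chow parameters by a known formula, and a
prescribed quota may force some coalitions to lie exactly on the threshold.
We handle both points with a different use of Lemma~\ref{lem:round}.

\begin{prop}\label{prop:quota}
Let $f$ be a weighted voting game with quota $q$. Given $q$, $c=\psi(f)$,
$\delta\in(0,1)$, and $\eta\in(0,1/2]$, one can find in time
$(n/\delta)^{O(1/\eta)}$ a weighted voting game $g$ with quota $q$ such that
\begin{equation}\label{eq:good}
\int_{[\eta,1-\eta]}\mu_p(f\ne g)\,d\xi(p)\le2\delta .
\end{equation}
\end{prop}

\begin{proof}
Let $\Delta=\{w\ge0:\sum_iw_i=1\}$ and $\ell_w=w\cdot x-q$. Call $w\in\Delta$
\emph{good} if $g=f_{\ell_w}$ satisfies~\eqref{eq:good}. By~\eqref{eq:reform},
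\begin{equation}\label{eq:b}
\langle h,\ell_w\rangle=w\cdot\psi(h)+b(h)\quad(w\in\Delta),
\qquad\text{where } b(h)=\sum_xh(x)\big(\pi_{|x|}-qm(x)\big).
\end{equation}
There is $w^*\in\Delta$ of polynomial bit length with $f=f_{\ell_{w^*}}$.
Indeed, take an optimal vertex of the linear program that maximizes $z\in[0,1]$
subject to $w\in\Delta$, $\ell_w\ge0$ on $f^{-1}(1)$, and $\ell_w\le-z$ on
$f^{-1}(0)$.

We run the algorithm of Fact~\ref{fact:ell}(ii), with a bit length bound that
covers both $\{w^*\}$ and the empty set. We answer each query $w$ with a
vector $a$, and we call the answer \emph{valid} if $a\cdot(w^*-w)>0$. If
$w\notin\Delta$, a violated constraint gives a valid answer. If $w\in\Delta$,
we clear the denominators of $\ell_w$ and apply Lemma~\ref{lem:round} with
$H=\lceil2r^2/\delta\rceil$. We let $h=f_{\hl}$, compute $\psi(h)$ and $b(h)$
exactly, and answer $a=c-\psi(h)$. By~\eqref{eq:b},
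\begin{equation}\label{eq:cut}
a\cdot(w^*-w)=\langle f-h,\ell_{w^*}\rangle-\sigma(w),
\qquad\text{where }\sigma(w)=\langle f-h,\ell_w\rangle .
\end{equation}
The first term on the right is nonnegative, since $(f-h)\ell_{w^*}\ge0$
pointwise. There are two cases.
\begin{itemize}
\item If $k=0$, then $h=f_{\ell_w}$, and $(f-h)(\ell_{w^*}-\ell_w)>0$ wherever
$f\ne h$. So either the answer is valid, or $h=f$ and $a=0$.
\item If $k>0$ and $\sigma(w)<0$, the answer is valid by~\eqref{eq:cut}.
If $k>0$ and $\sigma(w)\ge0$, then $w$ is good. To see this, let
$Z=\{x:|\hl(x)|\le H\}$, and let $\widetilde\ell$ be the positive multiple of
$\ell_w$ with $|\widetilde\ell-\hl|\le r$. Since $(f-h)\hl=-|f-h||\hl|$,
\eqref{eq:mass} gives
\[
0\le\langle f-h,\widetilde\ell\rangle\le2r^2-H\cdot m(\{f\ne h\}\setminus Z).
\]
So $m(\{f\ne h\}\setminus Z)\le\delta$. Outside $Z$ we have $h=f_{\ell_w}$, and
$\mu_p(Z)\le\delta$ for $p\in[\eta,1-\eta]$. Together with~\eqref{eq:mass},
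this gives~\eqref{eq:good}.
\end{itemize}

If we ever obtain $a=0$, the answer is not valid. Then $w$ is good in both
cases, and we output it. Otherwise all answers are nonzero, so they are correct
separation answers for the empty set, and the algorithm reports ``empty'' after
polynomially many queries. The answers cannot all be valid, since the same run
would then be a run on the nonempty set $\{w^*\}$. Hence some query has $k>0$
and $\sigma(w)\ge0$.

We cannot compute $\sigma(w)$, because $b(f)$ is unknown. But by~\eqref{eq:b}
we can compute $\sigma(w)-b(f)=w\cdot a-b(h)$. Among the queries with $k>0$, we
output one that maximizes this quantity. It has $\sigma(w)\ge0$, so it is good.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:semi}]
Apply Proposition~\ref{prop:quota} with $\delta=\eps\eta/(4n)$. For
$p\in[\eta,1-\eta]$ we have $|I^p_i(f-g)|\le\mu_p(f\ne g)/\eta$. So this range
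of $p$ contributes at most $2n\delta/\eta=\eps/2$ to $\|\psi(f)-\psi(g)\|_1$.
It remains to choose $\eta$ so that the other values of $p$ contribute at most
$\eps/2$. For (a), choose $\eta$ so that $[\eta,1-\eta]$ contains the support
of $\xi$.

For (b) and (c), let $h$ be either $f$ or $g$. By Markov's inequality,
\[
\E_{\mu_p}h\le\frac pq,\qquad 1-\E_{\mu_p}h\le\frac{1-p}{1-q}.
\]
The numbers $I_i^p(h)$ are nonnegative, and their sum is
$\frac{d}{dp}\E_{\mu_p}h$. For Lebesgue measure, the two end intervals
therefore contribute at most $\eta/q+\eta/(1-q)$ to $\|\psi(h)\|_1$. Taking
$\eta=\eps q(1-q)/4$ proves (b). For (c), Bessel's inequality gives
\[
\sum_iI_i^p(h)^2\le\frac{\E_{\mu_p}h\,(1-\E_{\mu_p}h)}{p(1-p)}
\le\frac1{q(1-q)} .
\]
It suffices to choose the constant $\eta$ so that $\xi$ has mass at most
$\eps\sqrt{q(1-q)}/4$ outside $[\eta,1-\eta]$.
\end{proof}

\section{Hardness of Approximation for the Shapley Value}

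\subsection{Statement and Proof Overview}

\begin{theorem}\label{thm:hard}
Unless $\mathrm{P}=\mathrm{NP}$, no polynomial time algorithm solves the
following problem. Given $c$ with $\|c-\Sh(f)\|_1\le2^{-n^{1/3}}$ for an
unknown weighted voting game $f$ with quota $3/4$, find a weighted voting game
$g$, with any quota, such that $\|\Sh(g)-c\|_\infty\le n^{-50}$.
\end{theorem}

In particular, unless $\mathrm{P}=\mathrm{NP}$, one cannot find in time
$\poly(n,1/\eps)$ a game whose distance from a target Shapley vector is within
$\eps$ of the optimum.

\paragraph{Proof Overview}
Under the Shapley value, a single coalition of constant size has inverse
polynomial weight. We represent each triple of a 3-dimensional matching
instance by such a coalition, and we let the winning ones form a perfect
matching. To make the game weighted, each triple needs players of its own.
Their Shapley values would reveal the matching, which the reduction does not
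know. We cancel this dependence, up to an exponentially small error, with a
chain of further coalitions whose total weights decrease geometrically.

\subsection{Proof of Theorem~\ref{thm:hard}}
For $0<s<n$, let $\omega_s=(s-1)!\,(n-s-1)!/(n-1)!$, and define
$\deg_i(f)=\sum_{S\ni i,\,S\ne[n]}\omega_{|S|}f(S)$. Comparing the coefficients
of $f(S)$ shows that every nonconstant weighted voting game satisfies
\begin{equation}\label{eq:sh}
\Sh_i(f)=\frac1n+\deg_i(f)-\frac1n\sum_j\deg_j(f).
\end{equation}

An instance of 3-dimensional matching is a set $\mathcal E\subseteq[k]^3$ of
$N\ge k$ triples. A subset of $\mathcal E$ is a \emph{perfect matching} if, for
each $d\in[3]$ and $u\in[k]$, exactly one of its triples $e$ has $e_d=u$.
Deciding whether one exists is NP-complete~\cite{Kar72}. We assume that $N$ is
large, and we set $M=1000N$ and $n=100NM^2=M^3/10$.

\paragraph{The Players}
Let $Y$ be the following set of $3M+1$ \emph{types} $y$, with coefficients
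$\lambda_y$:
\[
\lambda_{(j,j,j)}=2^{-j}\quad(0\le j\le M),\qquad
\lambda_{(j-1,j,0)}=\lambda_{(j-1,0,j)}=-2^{-j}\quad(1\le j\le M).
\]
Write $\mathbf 0=(0,0,0)$. A direct check gives
\begin{equation}\label{eq:margin}
\sum_{y:\,y_d=j}\lambda_y\in\{0,2^{-M}\}\qquad(d\in[3],\ 0\le j\le M).
\end{equation}
For each $d\in[3]$ there is a group of \emph{element players} $(d,u,y)$, with
$u\in[k]$ and $y\in Y$, and a group of \emph{chain players} $[d,e,j]$, with
$e\in\mathcal E$ and $0\le j\le M$. There are also two special players $v,v'$.
This makes at most $20NM$ players. The remaining $P$ players form the
\emph{pool}. We call the players in $O=[n]\setminus\{v,v'\}$ \emph{ordinary}.
Define
\[
C(e,y)=\{(d,e_d,y),\,[d,e,y_d]:d\in[3]\}.
\]
Let $\mathcal T$ consist of the sets $C(e,\mathbf 0)$ and the sets
$C(e,y)\cup X$, where $y\ne\mathbf 0$ and $X$ is an $M$-subset of the pool.

Among subsets $S$ of $O$, the family $\mathcal T$ is defined by $17$ linear
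equations $L_0=\dots=L_{16}=0$. Six of them say that $S$ has exactly one player
from each group. Given these, and after numbering the types and triples, each
label of a chosen player is a linear function of $S$. Two equations say that
the three labels $y$ agree, and two that the three labels $e$ agree. Six say
that $u=e_d$ and $j=y_d$ for the two players with index $d$, for each $d$. The
last one uses the form
\[
L_{16}(S)=|S|+M\cdot|S\cap\{(1,u,\mathbf 0):u\in[k]\}|-(M+6).
\]
All coefficients are integers of absolute value at most $n$, and
$|L_i(S)|\le n^2$. Hence $L=\sum_{i=0}^{16}(3n^2)^iL_i$ vanishes exactly on
$\mathcal T$. It has positive integer weights, $L(\emptyset)<0$, and
$L(O)\le n^{35}$. Also, $L(S)>0$ whenever $|S|>M+6$.

\paragraph{The Games}
Since $P-M\ge20NM^2$, we have
\[
\frac{\omega_8}{\omega_{M+8}}=\binom{n-9}{M}\Big/\binom{M+7}{7}
\le\frac{(1+1/M)^M}{8}\binom PM\le\binom PM .
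\]
So for $y\ne\mathbf 0$ we may let $\mathcal X_y$ consist of the
$\lfloor|\lambda_y|\,\omega_8/\omega_{M+8}\rfloor$ many $M$-subsets $X$ of the
pool with the largest values of $\sum_{i\in X}2^i$.

Fix $A\subseteq\mathcal E$. Call $(e,y)$ \emph{active} if $\lambda_y>0$ and
$e\in A$, or if $\lambda_y<0$ and $e\notin A$. Define a game $h_A$ on $O$ as
follows. A set outside $\mathcal T$ wins iff $L>0$. The set $C(e,\mathbf 0)$
wins iff $e\in A$. For $y\ne\mathbf 0$, the set $C(e,y)\cup X$ wins iff $(e,y)$
is active and $X\in\mathcal X_y$.

The game $h_A$ is weighted. List the types as $\mathbf 0$, followed by
$(j-1,j,0)$, $(j-1,0,j)$, $(j,j,j)$ for $j=1,\dots,M$. For fixed $e$, each set
$C(e,y)$ contains a chain player that appears in no earlier one. So real
weights on the chain players can give the sets $C(e,y)$ arbitrary prescribed
totals. With weight $2^i$ on pool player $i$, we obtain a form $L'$ whose LTF
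agrees with $h_A$ on $\mathcal T$. Adding a large multiple of $L$ to $L'$ gives
a representation of $h_A$ with positive weights.

Let $W$ be the total weight of this representation and $t>0$ its threshold.
The pool contains three disjoint winning sets, so $W>2t$. Give each of $v,v'$
the weight $(3W-4t)/2>W-t$, and use the threshold $3(W-t)$. The resulting game
$f_A$ has quota $3/4$. A coalition wins in $f_A$ iff it contains $v$ and $v'$
and its ordinary part wins in $h_A$.

\paragraph{The Target}
The vector $\deg(f_\emptyset)$ can be computed in polynomial time. Outside
$\mathcal T$ we use dynamic programming, since $L$ has polynomially bounded
weights. On $\mathcal T$ we use binomial coefficients, since $\mathcal X_y$
splits into at most $P$ blocks, each obtained by fixing the membership of some
number of the highest pool players.

Let $\delta_{\mathbf 0}=\omega_8$, and let
$\delta_y=\mathrm{sign}(\lambda_y)\,|\mathcal X_y|\,\omega_{M+8}$ for
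$y\neq\mathbf 0$. Adding a triple $e$ to $A$ changes $\deg(f_A)$ only in the
following coordinates:
\begin{itemize}
\item at each element player $(d,e_d,y)$, by $\delta_y$;
\item at $v$, $v'$, and the pool players, by computable amounts that do not
depend on $e$ or $A$;
\item at each chain player $[d,e,j]$, by $\sum_{y:\,y_d=j}\delta_y$.
\end{itemize}
By~\eqref{eq:margin}, the last amount has absolute value at most
$2^{-M}\omega_8+3M\omega_{M+8}\le2\cdot2^{-M}$.

Starting from $\deg(f_\emptyset)$, add $\delta_y$ at every element player
$(d,u,y)$, and add $k$ times the amounts in the second item. Substitute the
resulting vector for $\deg(f)$ in~\eqref{eq:sh}, and call the result $c$. This
takes polynomial time, and every perfect matching $A$ satisfies
\[
\|c-\Sh(f_A)\|_1\le4n2^{-M}\le2^{-n^{1/3}}.
\]

\paragraph{Recovering the Matching}
It remains to decode the output of the algorithm.

\begin{lemma}\label{lem:decode}
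Let $A$ be a perfect matching, let $f=f_A$, and let $g$ be a weighted voting
game with $\|\Sh(g)-\Sh(f)\|_\infty\le\zeta:=2n^{-50}$. After possibly
replacing $g$ by its dual, the triples $e$ with
$g(C(e,\mathbf 0)\cup\{v,v'\})=1$ form a perfect matching.
\end{lemma}

\begin{proof}
The game $g$ is not constant, since $\Sh(g)\ne0$. We first show that $v$ and
$v'$ may be assumed to have a veto in $g$. Recall that $\Sh_i$ is the
probability that $i$ is pivotal in a random order of the players. In $f$, the
pivot can be ordinary only if $v$ and $v'$ are among the first $M+8$ players.
This has probability at most $((M+8)/n)^2\le1/(4n)$. So in $g$ the pivot is
ordinary with probability less than $1/(2n)$.

Suppose that $S\mapsto g(S\cup\{v\})$ is not constant on subsets of $O$. Every
order of $O$ then has a pivot for this function, say in position $j$. If $v$ is
inserted before it and $v'$ after it, this player is pivotal in $g$. That
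happens with probability $j(n-1-j)/(n(n-1))\ge1/(2n)$, a contradiction. So this
function is constant, and so is the corresponding function for $v'$. If the two
constants differed, one of $v,v'$ would be a dictator in $g$, which is
impossible because $\Sh_v(f)=\Sh_{v'}(f)$. Passing to the dual if necessary,
both constants are $0$. Then every winning coalition of $g$ contains $v$
and $v'$.

For $S\subsetneq O$, let $z(S)=\omega_{|S|+2}\cdot(f-g)(S\cup\{v,v'\})$.
By~\eqref{eq:sh}, $\Sh_v-\Sh_i=\deg_v-\deg_i$ in both games. Therefore
\begin{equation}\label{eq:codeg}
\Big|\sum_{S\not\ni i}z(S)\Big|\le2\zeta\qquad(i\in O).
\end{equation}
The function $S\mapsto g(S\cup\{v,v'\})$ is the LTF of a form
$\ell(S)=1-\sum_{i\in O\setminus S}a_i$ with $0\le a_i\le2$. To get this form,
lower the threshold slightly so that $O$ wins strictly, rescale, and truncate
the weights at $2$. Similarly $L(S)/L(O)=1-\sum_{i\in O\setminus S}b_i$ with
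$0\le b_i\le1$. For every $S$ we have $z(S)L(S)\ge0$ and $z(S)\ell(S)\le0$.
Also $|L|\ge1$ outside $\mathcal T$. Hence
\[
n^{-35}\sum_{S\notin\mathcal T}|z(S)|
\le\sum_Sz(S)\Big(\frac{L(S)}{L(O)}-\ell(S)\Big)
=\sum_{i\in O}(a_i-b_i)\sum_{S\not\ni i}z(S)\le4n\zeta .
\]

Let $\Gamma=\sum_{S\in\mathcal T}z(S)$, and let $\Gamma_i$ be the same sum over
the sets that contain $i$. The last bound and~\eqref{eq:codeg} give
$|\Gamma-\Gamma_i|\le n^{-13}$ for all $i\in O$. Each set in $\mathcal T$ has
exactly one player from the first group, so the $\Gamma_i$ of this group sum to
$\Gamma$. Averaging over the group gives $|\Gamma|\le2n^{-13}$. Thus
$|\Gamma_i|\le3n^{-13}<n^{-8}\le\omega_8$ for all $i\in O$. For
$i=(d,u,\mathbf 0)$ we have
\[
\Gamma_i=\omega_8\Big(1-\big|\{e:e_d=u,\
g(C(e,\mathbf 0)\cup\{v,v'\})=1\}\big|\Big).
\]
This is an integer multiple of $\omega_8$, so it is zero.
\end{proof}

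To finish, run the assumed algorithm on $c$ for its polynomial time bound.
Check whether its output or the dual of its output yields a perfect matching.
By Lemma~\ref{lem:decode}, this succeeds exactly when a perfect matching
exists. This proves Theorem~\ref{thm:hard}.

\section{Conclusions}
Although exact inversion is intractable, an LTF can be reconstructed from its
Chow parameters to any accuracy in fully polynomial time. The method extends to
other semivalues, while the Shapley value meets an NP-hardness barrier at
inverse polynomial accuracy.

Several questions remain. The degree of our polynomial running time is very
large; can it be made practical? Theorem~\ref{thm:hard} allows an exponentially
small error in the target; does it hold for exactly realizable targets? Is
there an FPTAS for the normalized Banzhaf index? Finally, our algorithms need a
realizable or nearly realizable target. How well can one approximate the
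Banzhaf vector closest to an arbitrary target?

\begin{thebibliography}{NPSW21}\small

\bibitem[APL07]{APL07} H.~Aziz, M.~Paterson, and D.~Leech. Efficient algorithm
for designing weighted voting games. In \emph{IEEE INMIC}, 2007.

\bibitem[Ban65]{Ban65} J.~F. Banzhaf. Weighted voting doesn't work: A
mathematical analysis. \emph{Rutgers Law Review}, 19, 1965.

\bibitem[BDSV21]{BDSV21} H.~Bennett, A.~De, R.~A. Servedio, and E.-V.
Vlatakis-Gkaragkounis. Reconstructing weighted voting schemes from partial
information about their power indices. In \emph{COLT}, 2021.

\bibitem[Cho61]{Cho61} C.~K. Chow. On the characterization of threshold
functions. In \emph{Symposium on Switching Circuit Theory and Logical Design},
1961.

\bibitem[DDFS14]{DDFS14} A.~De, I.~Diakonikolas, V.~Feldman, and R.~A.
Servedio. Nearly optimal solutions for the Chow parameters problem and
low-weight approximation of halfspaces. \emph{J. ACM}, 61(2), 2014. Theorem
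numbers refer to arXiv:1206.0985.

\bibitem[DDS17]{DDS17} A.~De, I.~Diakonikolas, and R.~A. Servedio. The inverse
Shapley value problem. \emph{Games and Economic Behavior}, 105, 2017.

\bibitem[DNW81]{DNW81} P.~Dubey, A.~Neyman, and R.~J. Weber. Value theory
without efficiency. \emph{Mathematics of Operations Research}, 6, 1981.

\bibitem[DP19]{DP19} I.~Diakonikolas and C.~Pavlou. On the complexity of the
inverse semivalue problem for weighted voting games. In \emph{AAAI}, 2019.
arXiv:1812.11712.

\bibitem[DPPS22]{DPPS22} I.~Diakonikolas, C.~Pavlou, J.~Peebles, and
A.~Stewart. Efficient approximation algorithms for the inverse semivalue
problem. In \emph{AAMAS}, 2022.

\bibitem[Dye03]{Dye03} M.~Dyer. Approximate counting by dynamic programming.
In \emph{STOC}, 2003.

\bibitem[Gin70]{Gin70} J.~Ginibre. General formulation of Griffiths'
inequalities. \emph{Comm. Math. Phys.}, 16, 1970.

\bibitem[GLS88]{GLS88} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver.
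\emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem[GNR15]{GNR15} P.~Gopalan, N.~Nisan, and T.~Roughgarden. Public
projects, Boolean functions, and the borders of Border's theorem. In
\emph{EC}, 2015.

\bibitem[H{\aa}s94]{Has94} J.~H{\aa}stad. On the size of weights for threshold
gates. \emph{SIAM J. Discrete Math.}, 7, 1994.

\bibitem[JSS21]{JSS21} V.~Jain, A.~Sah, and M.~Sawhney. Anticoncentration
versus the number of subset sums. \emph{Advances in Combinatorics}, 2021:6.

\bibitem[Kar72]{Kar72} R.~M. Karp. Reducibility among combinatorial problems.
In \emph{Complexity of Computer Computations}, 1972.

\bibitem[KKZ12]{KKZ12} B.~de~Keijzer, T.~B. Klos, and Y.~Zhang. Solving
weighted voting game design problems optimally: Representations, synthesis,
and enumeration. arXiv:1204.5213, 2012.

\bibitem[Kur12]{Kur12} S.~Kurz. On the inverse power index problem.
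\emph{Optimization}, 61, 2012.

\bibitem[NPSW21]{NPSW21} J.~Nederlof, J.~Pawlewicz, C.~M.~F. Swennenhuis, and
K.~Wegrzycki. A faster exponential time algorithm for bin packing with a
constant number of bins via additive combinatorics. In \emph{SODA}, 2021.

\bibitem[OS11]{OS11} R.~O'Donnell and R.~A. Servedio. The Chow parameters
problem. \emph{SIAM J. Comput.}, 40, 2011.

\bibitem[Pri16]{Pri16} T.~M. Price. An inequality for the heat kernel on an
Abelian Cayley graph. arXiv:1612.07306, 2016.

\bibitem[RS17]{RS17} O.~Regev and N.~Stephens-Davidowitz. An inequality for
Gaussians on lattices. \emph{SIAM J. Discrete Math.}, 31, 2017.

\bibitem[SS54]{SS54} L.~S. Shapley and M.~Shubik. A method for evaluating the
distribution of power in a committee system. \emph{American Political Science
Review}, 48, 1954.

\end{thebibliography}
\end{document}
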